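\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts,mathptmx,cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\mC}{\mathcal{C}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\ais}{ai-semiring}
\newcommand{\lend}{{\triangleright}}
\newcommand{\rend}{{\triangleleft}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\var}{var}

\begin{document}

\title[Identities of linearly ordered semigroups and groups]{The decision problem for semiring identities\\ of linearly ordered semigroups and groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A linearly ordered semigroup becomes an additively idempotent semiring if the sum of two elements is defined as their maximum. We prove that no algorithm recognizes the identities of these semirings, and that the same holds for every class of them containing all linearly ordered nilpotent groups. The variety generated by any such class is nonfinitely based, and membership of a finite semiring in it is undecidable. We deduce that the free representable lattice-ordered group of rank~2 has unsolvable word problem; equivalently, one cannot decide whether a finite subset of the free group of rank~2 is positive in some two-sided order. The equational theories of semilinear residuated lattices and of $f$-rings are undecidable as well.
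\end{abstract}

\maketitle

\section{Background, motivation, and overview}
\label{sec:introduction}

An \emph{additively idempotent semiring}, or \emph{\ais}, is a structure $(R,+,\cdot)$ in which $(R,+)$ is a semilattice, $(R,\cdot)$ is a semigroup, and both distributive laws hold. It is partially ordered by the rule $a\le b\Leftrightarrow a+b=b$.

Chains give rise to \ais{}s in two ways. First, the order-preserving transformations of a chain $\mC$ form an \ais{} $\End(\mC)$ under point-wise maximum and composition. Second, the chain itself may carry a multiplication. A \emph{linearly ordered semigroup} is a semigroup with a linear order such that $a\le b$ implies $ac\le bc$ and $ca\le cb$. Letting $a+b:=\max\{a,b\}$ turns it into an \ais{}, and every \ais{} whose order is linear arises in this way. We call these \emph{chain semirings}. By an \emph{ordered group} we always mean a group that is a linearly ordered semigroup.

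The identities of semirings of the first kind are well understood. Let $\mC_m$ be the $m$-element chain. Gusev and Volkov~\cite{GV}, building on work of Dolinka~\cite{Do09}, proved that $\End(\mC_m)$ has a finite identity basis only for $m\le2$; see \cite{DGV,RYZ} for later developments. On the other hand, the identities common to all $\End(\mC_m)$ can be recognized by an algorithm. Colacito, Galatos, Metcalfe, and Santschi~\cite{CGMS} showed that they are the semiring identities of lattice-ordered groups ($\ell$-\emph{groups}), and the equational theory of $\ell$-groups is decidable by a theorem of Holland and McCleary~\cite{HM79} from 1979.

Much less is known about semirings of the second kind. The basic example is the max-plus semiring $(\mathbb Z,\max,+)$, whose identities are recognized by linear programming. Neither it nor any other class of nontrivial ordered groups has a finite basis of semiring identities; this was shown by Metcalfe and Santschi~\cite{MS25}, following~\cite{AEI}. Ordered groups satisfy more identities than linearly ordered monoids do~\cite{CGMS}. To our knowledge, the decidability of the equational theory has remained open for both classes. For groups, with inversion allowed, this is the word problem for free \emph{representable} $\ell$-groups, the two-sided counterpart of the Holland--McCleary theorem; see~\cite{CM19,CGMS}. The same question arises for semilinear (or representable) residuated lattices~\cite{JT02}.

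Undecidability has been known in the presence of defining relations. Glass and Gurevich~\cite{GG83} constructed a finitely presented $\ell$-group with unsolvable word problem, and Bludov and Glass~\cite{BG12} constructed a finitely presented orderable group with this property. These results do not apply directly to identities. An identity fails in a chain when certain \emph{strict} inequalities hold, and strict inequalities cannot force a relation: if they have a solution in an ordered group, then they have one in a suitably ordered free group.

We overcome this obstacle and answer all these questions in the negative with a single sequence of identities. We show that every variety of \ais{}s that contains the ordered nilpotent groups and is contained in the variety generated by chain semirings has undecidable equational theory. It has no finite identity basis either, for a strong reason: no algorithm recognizes its finite members. For $\ell$-groups, two variables suffice for undecidability. We also prove that the variety generated by the nilpotent $\ell$-groups, studied in~\cite{BG06}, has no recursively enumerable identity basis.

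Section~\ref{sec:systems} translates identities into systems of strict inequalities and outlines the proof. In Section~\ref{sec:group} we encode a machine in a finitely presented group. Section~\ref{sec:core} contains the main construction, which replaces the relations of this group by strict inequalities. The main results are collected in Section~\ref{sec:main}, where we also show that the semirings $\End(\mC_m)$ behave in the opposite way. We refer to \cite{BuSa81} for equational logic and to \cite{Gl99,KM94} for ordered groups.

\section{Identities and strict inequalities}
\label{sec:systems}

\subsection{Preliminaries}
For an alphabet $X$, the semigroup of nonempty words over $X$ is denoted by $X^+$, and the length of a word $w$ by $|w|$. Every term of an \ais{} equals a sum of words. We write
\begin{equation}\label{eq:basic}
w\le u_1+\dots+u_m
\end{equation}
for the identity $w+u_1+\dots+u_m=u_1+\dots+u_m$, where $w,u_1,\dots,u_m$ are words. Every identity of \ais{}s is equivalent to finitely many identities of this form.

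In a group, $x^y:=y^{-1}xy$ and $[x,y]:=x^{-1}x^y$. We use three classical facts.
\begin{itemize}
\item Free groups and torsion-free nilpotent groups can be made into ordered groups~\cite{Gl99}.
\item Let $N$ be a normal subgroup of $H$. If $H/N$ and $N$ are ordered, and the order of $N$ is invariant under conjugation by $H$, then $H$ is an ordered group under the \emph{lexicographic order}: $h>1$ if either $hN>N$, or $h\in N$ and $h>1$ in $N$.
\item Within the class of groups, nilpotency of class at most $k$ is defined by a semigroup identity~\cite{Ma53,NT63}. Hence a group that is a homomorphic image of a subsemigroup of a nilpotent group is nilpotent.
\end{itemize}

\subsection{Strict systems}
A \emph{strict system} is a finite list $\Sigma$ of formal inequalities $u_1<v_1,\dots,u_m<v_m$ between nonempty words. A \emph{solution} of $\Sigma$ in a linearly ordered semigroup is an assignment of values to the variables that makes all the inequalities true. With $\Sigma$ we associate the identity
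\[
\varepsilon(\Sigma):\qquad v_1v_2\cdots v_m\ \le\ \sum_{i=1}^m v_1\cdots v_{i-1}\,u_i\,v_{i+1}\cdots v_m .
\]

\begin{lemma}\label{lem:system}
If $\varepsilon(\Sigma)$ fails in a linearly ordered semigroup $S$, then $\Sigma$ has a solution in~$S$. If $S$ is an ordered group, the converse holds as well.
\end{lemma}

\begin{proof}
Since the order is linear, an assignment violates $\varepsilon(\Sigma)$ exactly when every summand on the right is strictly less than $v_1\cdots v_m$. This forces $u_i<v_i$, because $v_i\le u_i$ would make the $i$th summand at least $v_1\cdots v_m$. In a group, multiplication preserves strict inequalities, which gives the converse.
\end{proof}

\subsection{Outline of the proof}
We start with a finitely presented group $G$ in which one cannot effectively separate the words equal to 1 from those that survive in a torsion-free nilpotent quotient. Each defining relation $u=v$ of $G$ is replaced by the inequalities $u<vc$ and $v<uc$, where the new variable $c$ plays the role of an error. A derivation in $G$ then gives an inequality whose error is a power of $c$.

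No bound on this power is available, so we have to control all powers of $c$ at once. We find four strict inequalities that imply $c^kd\le z$ for every $k$. The implication uses no cancellation and is valid in every linearly ordered semigroup. At the same time, the four inequalities have a solution with $c>1$ in an ordered nilpotent group. This is what allows one argument to cover all classes between the two extremes.

\section{The group $G$}
\label{sec:group}

The goal of this section is Proposition~\ref{prop:group}. Results of this type go back to Gurevich for finite semigroups (see~\cite{GL84}) and to Kharlampovich~\cite{Kh83} for finite nilpotent groups. We need torsion-free quotients, so we give a complete proof.

\subsection{A machine and a semigroup presentation}
A \emph{two-counter machine} has finitely many states, among them an initial state $q_0$ and two halting states $q_+$ and $q_-$. Each non-halting state has exactly one instruction. The instruction either increments one of the counters and passes to a state $q'$, or it tests one of the counters, passing to a state $q''$ if the counter is zero and otherwise decrementing it and passing to a state $q'$. Let $P_+$ and $P_-$ be the sets of numbers $n$ for which the computation started at $q_0$ with counter values $n$ and $0$ halts at $q_+$ and at $q_-$, respectively.

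By Minsky's theorem~\cite[Chapter~14]{Mi67}, such machines compute all partial recursive functions, with the argument $k$ supplied as $2^k$. We may therefore fix a machine for which the recursively enumerable sets $P_+$ and $P_-$ are \emph{recursively inseparable}: no recursive set contains one of them and is disjoint from the other.

Let $\Delta$ consist of the states and the letters $a,b,\lend,\rend,\tau$. The configuration with state $q$ and counter values $i,j$ is written as the word $\lend a^iqb^j\rend$. Put $w_n:=\lend a^nq_0\rend$. Let $\sim$ be the congruence on $\Delta^+$ generated by the relations $\tau x=x\tau$ for $x\in\Delta$, together with the following relations for the instruction at each non-halting state $q$:
\begin{equation}\label{eq:rules}
\begin{array}{lll}
&\text{first counter}&\text{second counter}\\[2pt]
\text{increment:}& q=aq'\tau,& q=q'b\tau,\\
\text{test:}& aq=q'\tau,\ \ \lend q=\lend q''\tau,\qquad & qb=q'\tau,\ \ q\rend=q''\rend\tau.
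\end{array}
\end{equation}
Both sides of every relation have length at most 3.

\begin{lemma}\label{lem:machine}
\textup{(a)} If $n\in P_+$, then the $\sim$-class of $w_n$ contains a word involving $q_+$.

\textup{(b)} If $n\in P_-$, then this class is finite, and none of its words involves $q_+$.

\textup{(c)} If $n\notin P_+\cup P_-$, then this class contains arbitrarily long words.
\end{lemma}

\begin{proof}
If the machine passes from $w_n$ to a configuration $\kappa$ in $k$ steps, then $w_n\sim\kappa\tau^k$. This gives (a) and (c).

For (b), suppose that the computation ends in a configuration $\lambda$ after $T$ steps. Consider the following property of a word: erasing its letters $\tau$ leaves a configuration $\kappa$, and the machine passes from $\kappa$ to $\lambda$ in exactly $T-k$ steps, where $k$ is the number of erased letters. The word $w_n$ has this property. The relations $\tau x=x\tau$ change neither $\kappa$ nor $k$. A relation from \eqref{eq:rules}, applied in either direction, exchanges pairs $(\kappa,k)$ and $(\kappa',k+1)$ in which $\kappa'$ is the successor of $\kappa$. As the machine is deterministic and $\lambda$ has no successor, the property is preserved. So all words in the class have it.

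In each of these words, $k\le T$ and the counter values differ from those of $\lambda$ by at most $T$. Hence the class is finite. The state of $\kappa$ is not $q_+$, because the computation from $\kappa$ ends at $q_-$.
\end{proof}

\subsection{Passing to commutators}
Call a word in $\Delta^+$ \emph{short} if its length is at most 3. Let $G$ be the group with generators $e_{ij}(u)$, where $0\le i\le4$, $1\le j\le4$, $i\ne j$, and $u$ is short, and with the defining relations
\begin{align}
[e_{ij}(u),e_{k\ell}(v)]&=1&&\text{if $j\ne k$ and $\ell\ne i$},\label{eq:g1}\\
[e_{ij}(u),e_{jk}(v)]&=e_{ik}(uv)&&\text{if $i,j,k$ are distinct and $uv$ is short},\label{eq:g2}\\
e_{ij}(u)&=e_{ij}(v)&&\text{if $u=v$ is a generating relation of $\sim$},\label{eq:g3}\\
e_{ij}(q_+)&=1.\label{eq:g4}
\end{align}
This presentation is finite. Relations \eqref{eq:g1} and \eqref{eq:g2} are among the Steinberg relations for elementary matrices. The next lemma extends them from short words to all words, in the spirit of Krsti\'c and McCool's finite presentation of Steinberg groups over free rings~\cite{KrMc}. In the lemma and its proof, all variable indices range over $\{1,2,3,4\}$.

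\begin{lemma}\label{lem:steinberg}
There are elements $g_k(w)\in G$, $w\in\Delta^+$, such that $g_k(w)=e_{0k}(w)$ for short $w$ and, for all $w\in\Delta^+$, all short $u$, and all $i\ne j$,
\begin{itemize}
\item[\textup{(a)}] $[g_i(w),e_{ij}(u)]=g_j(wu)$;
\item[\textup{(b)}] $g_k(w)$ commutes with $e_{ij}(u)$ whenever $k\ne i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m\ge4$. Assume that the elements have been defined for all words of length less than $m$, that they satisfy (b), and that (a) holds whenever $|wu|<m$. For $m=4$, this follows from \eqref{eq:g1} and \eqref{eq:g2}.

Fix an index $k$ and a word $w$ of length $m$. For $i\ne k$ and $\ell\in\{1,2,3\}$, write $w=w'w''$ with $|w''|=\ell$ and put
\[
h(i,\ell):=[g_i(w'),e_{ik}(w'')].
\]
By (b) and \eqref{eq:g1},
\begin{equation}\label{eq:commute}
h(i,\ell)\ \text{ commutes with each }\ e_{rs}(v)\ \text{ such that }\ r\notin\{i,k\}\ \text{ and }\ s\ne i.
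\end{equation}
We claim that $h(i,\ell)$ depends on neither $i$ nor $\ell$.

Let $\ell\in\{2,3\}$ and write $w=w'u\alpha$, where $\alpha$ is a letter and $|u\alpha|=\ell$. Take $i,j$ such that $i,j,k$ are distinct, and set
\[
f:=g_i(w'),\quad x:=e_{ij}(u),\quad y:=e_{jk}(\alpha),\quad z:=[x,y]=e_{ik}(u\alpha).
\]
Then $f$ commutes with $y$, and $x$ commutes with $z$. Hence $x^y=zx$ and
\[
[f,x]^y=[f,zx]=[f,x][f,z]^x,
\]
that is, $[[f,x],y]=[f,z]^x$. Since $[f,x]=g_j(w'u)$ by (a), we obtain
\begin{equation}\label{eq:conjugate}
h(j,1)=h(i,\ell)^{e_{ij}(u)}.
\end{equation}
Let $i'$ be the fourth index. The same calculation gives $h(j,1)=h(i',\ell)^{e_{i'j}(u)}$. The element $e_{ij}(u)$ commutes with $h(i',\ell)$ by \eqref{eq:commute} and with $e_{i'j}(u)$ by \eqref{eq:g1}. So it commutes with $h(j,1)$, and \eqref{eq:conjugate} becomes $h(j,1)=h(i,\ell)$. This holds for any two distinct indices $i,j$ among the three that differ from $k$, and the claim follows.

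Define $g_k(w)$ as the common value of the elements $h(i,\ell)$. Then (a) holds whenever the product of the two words has length $m$. For (b), take $e_{rs}(v)$ with $r\ne k$, choose $i\notin\{k,r,s\}$, and apply \eqref{eq:commute}.
\end{proof}

Put $\gamma_n:=g_1(w_n)$. By Lemma~\ref{lem:steinberg}(a), a group word representing $\gamma_n$ can be computed from $n$.

\begin{proposition}\label{prop:group}
If $n\in P_+$, then $\gamma_n=1$ in $G$. If $n\in P_-$, then $\gamma_n$ has a nontrivial image in a torsion-free nilpotent quotient of $G$. If $n\notin P_-$, then $\gamma_n$ has trivial image in every nilpotent quotient of $G$.
\end{proposition}

\begin{proof}
Let $u=v$ be a generating relation of $\sim$. By \eqref{eq:g3} and Lemma~\ref{lem:steinberg}(a), we have $g_j(wu)=g_j(wv)$ for every $j$ and every word $w$, possibly empty. Appending letters one at a time and using Lemma~\ref{lem:steinberg}(a) again, we see that $g_j$ is constant on $\sim$-classes. In the same way, \eqref{eq:g4} shows that $g_j(w)=1$ if $w$ involves $q_+$. Also, $g_j(w)$ is an iterated commutator of $|w|$ generators, so it lies in the $|w|$th term of the lower central series of $G$. The first and the third statements now follow from Lemma~\ref{lem:machine}(a),(c).

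Let $n\in P_-$, and let $W$ be the set of all nonempty factors of the words in the $\sim$-class of $w_n$. This set is a union of $\sim$-classes and is closed under taking nonempty factors. By Lemma~\ref{lem:machine}(b), it is finite and omits $q_+$. Let $R$ be the free abelian group on the $\sim$-classes contained in $W$. Denote by $\overline u$ the class of $u$ if $u\in W$, and put $\overline u:=0$ otherwise. The rule $\overline u\cdot\overline v:=\overline{uv}$ makes $R$ a nilpotent associative ring.

Consider the group $U:=1+M_5(R)$, with rows and columns indexed by $0,\dots,4$. It is nilpotent, since the subgroups $1+M_5(R^k)$ form a central series. It is torsion-free: if $(1+r)^k=1$ with $k\ge1$, then $r\bigl(k+\binom k2r+\cdots\bigr)=0$, and the second factor is invertible over $\mathbb Q$, whence $r=0$. With $E_{ij}$ denoting the matrix units, the matrices $1+\overline uE_{ij}$ satisfy \eqref{eq:g1}--\eqref{eq:g4}. We thus get a homomorphism $G\to U$. By Lemma~\ref{lem:steinberg}(a), it sends $\gamma_n$ to $1+\overline{w_n}E_{01}\ne1$.
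\end{proof}

\section{The systems $\Sigma_n$}
\label{sec:core}

Fix a finite presentation of $G$ as a semigroup. Its alphabet $X$ consists of the generators of $G$, letters for their inverses, and a letter $\iota$ for the identity element. Its relations say that $\iota$ is an identity, that the inverse letters are inverses, and that each relator of $G$ equals $\iota$. For each $n$, compute a word $p_n\in X^+$ representing $\gamma_n$.

Take five new variables $c,d,s,t,z$. The strict system $\Sigma_n$ consists of the inequalities
\begin{gather}
u<vc,\quad v<uc\qquad\text{for each relation $u=v$ of the presentation},\label{eq:s1}\\
cx<xc^2\qquad\text{for each $x\in X$},\label{eq:s2}\\
cd<tds,\qquad ct<tc,\qquad d<z,\qquad tzs<z,\label{eq:s3}\\
\iota z<p_nd.\label{eq:s4}
\end{gather}
Only the last of them depends on $n$.

\subsection{From a solution to a quotient of $G$}

\begin{proposition}\label{prop:sound}
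Suppose that $\Sigma_n$ has a solution in a linearly ordered semigroup $S$. Then $\gamma_n$ has a nontrivial image in a quotient of $G$ that is a homomorphic image of a subsemigroup of~$S$.
\end{proposition}

\begin{proof}
In inequalities, we let words stand for their values under the solution; a factor $c^0$ is to be omitted. For $u,v\in X^+$, write $u\preceq v$ if $u\le vc^k$ for some $k\ge0$. This relation is reflexive, transitive, and stable under multiplication on the left. By \eqref{eq:s2}, we have $c^kx\le xc^{2k}$ for $x\in X$. So $u\le vc^k$ implies $ux\le vxc^{2k}$, and $\preceq$ is stable under multiplication on the right as well. Therefore
\[
u\equiv v\ \Leftrightarrow\ u\preceq v\ \text{ and }\ v\preceq u
\]
defines a congruence on $X^+$. By \eqref{eq:s1}, it contains the defining relations of $G$, so $\overline G:=X^+/{\equiv}$ is a quotient of $G$. Words with the same value in $S$ are congruent. Hence $\overline G$ is a homomorphic image of the subsemigroup of $S$ generated by the values of the letters from $X$.

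Next we show that
\begin{equation}\label{eq:bound}
c^kd\le z\quad\text{for all }k\ge0.
\end{equation}
For $k=0$, this is given by the third inequality in \eqref{eq:s3}. If $c^kd\le z$, then the other three inequalities give
\[
c^{k+1}d=c^k(cd)\le c^ktds\le tc^kds\le tzs\le z.
\]

If $\gamma_n$ had trivial image in $\overline G$, we would have $p_n\le\iota c^k$ for some $k$. Then \eqref{eq:bound} would yield $p_nd\le\iota c^kd\le\iota z$, contradicting \eqref{eq:s4}.
\end{proof}

\subsection{From a quotient of $G$ to a solution}

\begin{lemma}\label{lem:gadget}
The inequalities \eqref{eq:s3} have a solution with $c>1$ in an ordered nilpotent group.
\end{lemma}

\begin{proof}
Let $A$ be the free abelian group with basis $f_1,f_2,f_3,f_4$, written additively. Order it by declaring an element positive if its first nonzero coordinate is positive. The automorphism
\[
f_1\mapsto f_1-f_2,\qquad f_2\mapsto f_2+f_3,\qquad f_3\mapsto f_3+f_4,\qquad f_4\mapsto f_4
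\]
is unitriangular and so preserves the order. Let $K:=A\rtimes\langle t\rangle$, where $t$ has infinite order and $f\mapsto tft^{-1}$ is this automorphism. Then $K$ is nilpotent, and it is an ordered group under the lexicographic order.

Put $s:=t^{-1}$, $z:=f_1$, $d:=2f_2$, and $c:=f_3$. Then $c$ is positive and $d<z$. Further,
\[
cd=2f_2+f_3<2f_2+2f_3=tds,\qquad c<f_3+f_4=tct^{-1},\qquad tzs=f_1-f_2<z.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:complete}
If $\gamma_n$ has a nontrivial image in a torsion-free nilpotent quotient $H$ of $G$, then $\Sigma_n$ has a solution in an ordered nilpotent group.
\end{proposition}

\begin{proof}
Make $H$ an ordered group. Reversing the order if necessary, we may assume that the image of $\gamma_n$ exceeds 1. Let $K$ be the group from Lemma~\ref{lem:gadget}, and order the nilpotent group $H\times K$ lexicographically, comparing the $H$-coordinates first. Assign to the letters from $X$ their images in $H$, and to $c,d,s,t,z$ the elements of $K$ provided by the lemma.

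The inequalities \eqref{eq:s1} hold because $u=v$ in $H$ and $c>1$. The inequalities \eqref{eq:s2} hold because $c>1$ and $c$ commutes with $H$. The lemma gives \eqref{eq:s3}, and \eqref{eq:s4} holds in the $H$-coordinate.
\end{proof}

\subsection{Reduction to two variables}
For groups, the number of variables can be lowered to two. We use wreath products, as in B.~H.~Neumann's embedding theorems for ordered groups~\cite{Ne60}.

\begin{lemma}\label{lem:two}
Let $r_1,\dots,r_m$ be group words in $x_1,\dots,x_k$, and let $r_j'$ be obtained from $r_j$ by substituting $[y^{x^i},y]$ for each $x_i$. The inequalities $r_1>1,\dots,r_m>1$ have a common solution in some ordered group if and only if the inequalities $r_1'>1,\dots,r_m'>1$ do.
\end{lemma}

\begin{proof}
The `if' part is clear. For an ordered group $H$, the restricted wreath product $H\wr\mathbb Z$ is generated by the finitely supported functions $f\colon\mathbb Z\to H$ and a shift $\sigma$ with $f^\sigma(i)=f(i-1)$. Declare a function positive if its value at the largest point of its support exceeds 1, and extend this order lexicographically to $H\wr\mathbb Z$. If $(h_1,\dots,h_k)$ is a solution in $H$, then any functions $f_1,\dots,f_k$ that are trivial at all positive integers and satisfy $f_i(0)=h_i$ form a solution in $H\wr\mathbb Z$. Indeed, $r_j(f_1,\dots,f_k)$ is trivial at all positive integers, and its value at 0 is $r_j(h_1,\dots,h_k)>1$.

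We apply this observation twice. Let $b_i$ be the function with $b_i(-1)=h_i$ that is trivial elsewhere. Then the functions $[b_i,\sigma]=b_i^{-1}b_i^\sigma$ form a solution in $H_1:=H\wr\mathbb Z$. In $H_1\wr\mathbb Z$, let $x$ be the shift, and let $y$ be the function with $y(0)=\sigma$ and $y(-i)=b_i$ for $1\le i\le k$ that is trivial elsewhere. The function $[y^{x^i},y]$ is trivial at all positive integers, and its value at 0 is $[b_i,\sigma]$. So these functions form a solution too.
\end{proof}

\section{Main results}
\label{sec:main}

\subsection{Semirings}
The following statement is the source of all our undecidability results.

\begin{theorem}\label{thm:main}
There are recursively inseparable, recursively enumerable sets $P_+,P_-$ and a computable sequence $\varepsilon_0,\varepsilon_1,\dotsc$ of semiring identities in a fixed finite set of variables such that
\begin{itemize}
\item[\textup{(i)}] if $n\in P_+$, then $\varepsilon_n$ holds in every linearly ordered semigroup;
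\item[\textup{(ii)}] $\varepsilon_n$ fails in some ordered nilpotent group if and only if $n\in P_-$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\varepsilon_n:=\varepsilon(\Sigma_n)$. Suppose that $\varepsilon_n$ fails in a linearly ordered semigroup $S$. By Lemma~\ref{lem:system} and Proposition~\ref{prop:sound}, $\gamma_n$ has a nontrivial image in a quotient $\overline G$ of $G$ that is a homomorphic image of a subsemigroup of $S$. Then $n\notin P_+$ by Proposition~\ref{prop:group}. If $S$ is a nilpotent group, then $\overline G$ is nilpotent, and the same proposition gives $n\in P_-$.

Conversely, if $n\in P_-$, then $\Sigma_n$ has a solution in an ordered nilpotent group by Propositions~\ref{prop:group} and~\ref{prop:complete}. By Lemma~\ref{lem:system}, $\varepsilon_n$ fails in that group.
\end{proof}

Let $\mathfrak L$ and $\mathfrak N$ be the varieties of \ais{}s generated by all chain semirings and by all ordered nilpotent groups, respectively.

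\begin{theorem}\label{thm:semirings}
Let $\mathfrak V$ be a variety of \ais{}s with $\mathfrak N\subseteq\mathfrak V\subseteq\mathfrak L$. Then
\begin{itemize}
\item[\textup{(a)}] no algorithm decides whether an identity holds in $\mathfrak V$;
\item[\textup{(b)}] no algorithm decides whether a finite \ais{} belongs to $\mathfrak V$;
\item[\textup{(c)}] $\mathfrak V$ is nonfinitely based.
\end{itemize}
Moreover, $\mathfrak N$ has no recursively enumerable identity basis.
\end{theorem}

\begin{proof}
The set of all $n$ such that $\varepsilon_n$ holds in $\mathfrak V$ contains $P_+$ and is disjoint from $P_-$. This proves (a). For $\mathfrak V=\mathfrak N$, this set is the complement of $P_-$, which is not recursively enumerable. The consequences of a recursively enumerable set of identities are recursively enumerable, so the last statement follows.

For (b), take an identity of the form \eqref{eq:basic}. Let $Y$ be its set of variables, $N$ the greatest length of its words, and $M$ the number of words in $Y^+$ of length at most $N$. We claim that if the identity fails in $\mathfrak V$, then it fails in a member of $\mathfrak V$ with at most $2^M$ elements.

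Let $\mF$ be the free semiring of $\mathfrak V$ over $Y$. Since $(\mathbb Z,\max,+)$ lies in $\mathfrak V$, there is a homomorphism $\deg\colon\mF\to(\mathbb Z,\max,+)$ sending every variable to 1. The degree of a sum of words is the greatest length of a summand. The set $I:=\{f\in\mF\mid\deg f>N\}$ is an ideal for both addition and multiplication, so collapsing it gives a semiring $\mF/I\in\mathfrak V$. Each element outside $I$ is a nonempty sum of words of length at most $N$, whence $|\mF/I|\le2^M$. The two sides of our identity are distinct in $\mF$ and lie outside $I$. They therefore remain distinct in $\mF/I$, and the claim is proved.

An algorithm recognizing the finite members of $\mathfrak V$ would let us list those with at most $2^M$ elements and test the identity in each of them. This contradicts (a), since all $\varepsilon_n$ are of the form \eqref{eq:basic}. Finally, a finite identity basis would provide such an algorithm, so (c) follows from (b).
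\end{proof}

\subsection{Lattice-ordered groups and related structures}
An $\ell$-group is \emph{representable} if it is a subdirect product of ordered groups. Representable $\ell$-groups form a variety, which contains all nilpotent $\ell$-groups; see~\cite{KM94}. When a semiring identity is evaluated in a lattice-ordered structure, $+$ is read as $\vee$.

\begin{theorem}\label{thm:groups}
Let $k\ge2$.
\begin{itemize}
\item[\textup{(a)}] The free representable $\ell$-group of rank $k$ has unsolvable word problem.
\item[\textup{(b)}] No algorithm decides, given a finite subset of the free group $F_k$ of rank $k$, whether $F_k$ has a two-sided linear order in which all elements of the subset exceed~$1$.
\item[\textup{(c)}] Every variety of representable $\ell$-groups containing all nilpotent $\ell$-groups has undecidable equational theory. The variety generated by all nilpotent $\ell$-groups has no recursively enumerable identity basis.
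\end{itemize}
\end{theorem}

\begin{proof}
Rewrite each inequality $u<v$ of $\Sigma_n$ as $vu^{-1}>1$ and apply Lemma~\ref{lem:two}. We obtain, computably from $n$, words $r_1',\dots,r_m'\in F_2\subseteq F_k$. By Lemma~\ref{lem:system} and Theorem~\ref{thm:main}, the inequalities $r_j'>1$ have a common solution in some ordered group if $n\in P_-$, and have none if $n\in P_+$.

They have no common solution in any ordered group exactly when
\[
(r_1'\wedge\dots\wedge r_m')\vee1=1
\]
holds in all ordered groups, that is, when this equality holds for the generators of the free representable $\ell$-group of rank $k$. This proves (a).

An order as in (b) for the subset $\{r_1',\dots,r_m'\}$ gives a solution in $F_k$. Conversely, a solution gives a homomorphism from $F_k$ to an ordered group under which all $r_j'$ become positive. The restriction of any two-sided order of $F_k$ to the kernel is invariant under conjugation, and the resulting lexicographic order of $F_k$ makes all $r_j'$ positive. This proves (b).

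A nilpotent $\ell$-group is a subdirect product of ordered nilpotent groups. By Theorem~\ref{thm:main}, $\varepsilon_n$ therefore holds in all nilpotent $\ell$-groups exactly when $n\notin P_-$, and it holds in all representable $\ell$-groups when $n\in P_+$. Now (c) follows as in the proof of Theorem~\ref{thm:semirings}.
\end{proof}

Recall that \emph{representable distributive $\ell$-monoids}~\cite{CGMS}, \emph{semilinear residuated lattices}~\cite{JT02}, and (associative) \emph{$f$-rings}~\cite{BP56} are the subdirect products of linearly ordered monoids, linearly ordered residuated lattices, and linearly ordered rings, respectively.

\begin{corollary}\label{cor:others}
The equational theories of representable distributive $\ell$-monoids, of semilinear residuated lattices, of cancellative semilinear residuated lattices, and of $f$-rings are undecidable.
\end{corollary}

\begin{proof}
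The first three classes satisfy $\varepsilon_n$ for $n\in P_+$. They contain all ordered groups, the residuals being $x^{-1}y$ and $yx^{-1}$, so they violate $\varepsilon_n$ for $n\in P_-$.

For $f$-rings, read $+$ in $\varepsilon_n$ as $\vee$ and replace each variable $x$ by $x\vee0$. The nonnegative elements of a linearly ordered ring form a linearly ordered semigroup under multiplication. So the new identity holds in all $f$-rings if $n\in P_+$. If $n\in P_-$, take an ordered group $H$ violating $\varepsilon_n$. Order the group ring $\mathbb Z[H]$ by the sign of the coefficient at the largest element of the support. This linearly ordered ring contains $H$, with its order, among its positive elements, and so violates the new identity.
\end{proof}

\subsection{Comparison with endomorphism semirings}
The analogue of Theorem~\ref{thm:semirings}(b) fails for the variety generated by all $\End(\mC_m)$. Membership in the variety $\var\mR$ generated by a finite algebra $\mR$ is decidable, so this follows from the next proposition. The first rounding step in its proof is the familiar finite model argument for chains; compare \cite{HM79,CGMS}.

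\begin{proposition}\label{prop:end}
An $n$-element \ais{} $\mR$ belongs to the variety generated by all semirings $\End(\mC_m)$ if and only if it belongs to $\var\End(\mC_{n+1})$.
\end{proposition}

\begin{proof}
Only necessity needs proof. Suppose that an identity \eqref{eq:basic} over a finite alphabet $Y$ fails in $\mR$ under a substitution $\varphi$. We show that it fails in $\End(\mC_{n+1})$. Put $\rho_0:=\sum_i\varphi(u_i)$ and $U:=\{u\in Y^+\mid\varphi(u)\le\rho_0\}$.

For every finite nonempty $U'\subseteq U$, the identity $w\le\sum_{u\in U'}u$ fails in $\mR$, and hence in some $\End(\mC_m)$. So $Y$ acts by order-preserving maps on a finite chain $Q$ with a point $q$ such that $qu<qw$ for all $u\in U'$. Keep only the least element of $Q$ and the points $qw'$, where $w'$ is a possibly empty prefix of $w$, and round the image under each letter down to the nearest retained point. This leaves $qw$ unchanged and does not increase any $qu$. We may thus assume that $|Q|\le|w|+2$. There are only finitely many such pointed actions, so one of them satisfies $qu<qw$ for all $u\in U$.

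For this action and $\rho\in\mR$, put $f(\rho):=\max\{qu\mid u\in Y^+,\ \varphi(u)\le\rho\}$ whenever the set is nonempty. Then $f(\rho)y\le f(\rho\varphi(y))$ for $y\in Y$. Let $Q'$ consist of $q$ and all points $f(\rho)$, so that $|Q'|\le n+1$. Taking for $\rho$ the greatest element of $\mR$, we see that $Q'$ contains the greatest point of $qY^+$. We can therefore define an order-preserving action $*$ on $Q'$ by rounding the image under each letter up to the nearest point of $Q'$. Induction on $|u|$ gives $qu\le q*u\le f(\varphi(u))$. Hence
\[
q*u_i\le f(\rho_0)<qw\le q*w\quad\text{for all }i.
\]
So the identity fails in $\End(Q')$. This semiring embeds into $\End(\mC_{n+1})$: add points at the top of $Q'$ and let every transformation fix them.
\end{proof}

\begin{remark}
Section~\ref{sec:core} applies to any finitely presented group, and the proof of Proposition~\ref{prop:complete} gives a solution in an ordered group for any orderable quotient $H$. Using the group of Bludov and Glass~\cite{BG12} in place of $G$, one gets a second proof of undecidability for the classes that contain \emph{all} ordered groups. Section~\ref{sec:group} is what gives the results on nilpotent groups.
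\end{remark}

\begin{remark}
Theorem~\ref{thm:semirings} does not cover the variety generated by the \emph{finite} chain semirings. Indeed, let $\Sigma$ consist of $z<xzy$ and $xzy^2<z$. Any solution satisfies $x^kzy^{2k}\le z<x^kzy^k$ for all $k\ge1$, which is impossible in a finite semigroup, where $y^k=y^{2k}$ for some $k$. So $\varepsilon(\Sigma)$ holds in all finite chain semirings. It fails in $(\mathbb Z,\max,+)$, as $x=3$, $y=-2$, $z=0$ shows. We do not know whether the equational theory of finite chain semirings is decidable.
\end{remark}

\end{document}
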